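# Approximation of optimal multi-item auctions with finitely many moment constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maximizing revenue from additive bidders with independent values is a basic problem of mechanism design. It is #P-hard, and the known polynomial-time algorithms for general distributions guarantee only a constant fraction of the optimum. We approach it by replacing marginal laws with finitely many moments. We obtain a randomized polynomial-time approximation scheme for arbitrary numbers of bidders and items, whose output is exactly Bayesian incentive compatible. For one buyer and $n$ items, we also prove that $n+C(\varepsilon)$ lotteries extract a fraction $1-\varepsilon$ of the optimal revenue. This answers a question of Babaioff, Gonczarowski and Nisan, with the optimal order in $n$.

## 1 Introduction

Our purpose is to show that revenue-optimal auctions can be approximated to any fixed accuracy in polynomial time. In the basic instance, one buyer has independent values $v=(v_1,\dots,v_n)$ for $n$ items. The seller chooses allocation probabilities $x(v)\in[0,1]^n$ and a payment $p(v)$ to maximize $\mathbb E\,p(v)$, subject to

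$$u(v):=v\cdot x(v)-p(v)\ \ge\ \max\{0,\ v\cdot x(v')-p(v')\}\qquad\text{for all }v,v'.\tag{1.1}$$

With $m$ bidders there are $m$ such problems, coupled by the requirement that each item be sold at most once. Myerson [16] solved the case $n=1$.

One can introduce variables for every value vector and solve a linear program [2, 6], but its size is exponential in $n$. Exact optimization is #P-hard already for one buyer [9].

Most subsequent work has therefore sought approximations. Simple mechanisms achieve a constant fraction of the optimum, for one buyer [4] and for several [7, 18]. Approximation schemes are known under symmetry and boundedness assumptions [10], or under hazard rate assumptions [8]. For a single unit-demand buyer there is a quasi-polynomial scheme [14]. To our knowledge, the existence of a polynomial-time scheme for general independent values has remained open, even for one additive buyer.

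A related question concerns the number of lotteries that must be offered. Babaioff, Gonczarowski and Nisan [3] proved that a finite number, depending only on $n$ and $\varepsilon$, suffices for a fraction $1-\varepsilon$ of the revenue. Their bound is at least exponential in $n$, and they asked whether a polynomial bound holds for fixed $\varepsilon$.

Our approach has a parallel in optimal transport. Alfonsi, Coyaud, Ehrlacher and Lombardi [1] relax constraints on marginal laws into finitely many moment constraints. They obtain optimizers whose number of atoms is governed by the number of moments, and in symmetric problems it is independent of the number of marginals. Two steps of our proof can be viewed in similar terms.

- The supply constraint for an item is a condition on the marginal laws of the bidders' allocation probabilities. We relax it to $O(\varepsilon^{-2})$ moment constraints, whatever the number of bidders. Their multipliers separate the auction into one-buyer problems with convex production costs.
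- In a one-buyer problem, we describe each item by a bounded number of moments and average the optimal mechanism over items with close moments. Apart from options aimed at very large values, the resulting menu has size independent of $n$.

This gives the approximation scheme (Theorem 5.1) and the bound $n+C(\varepsilon)$ on menu size (Theorem 3.6). The dependence on $\varepsilon$ is of tower type, so the scheme is not meant for numerical use.

Several ingredients come from earlier work. The separation of large and small values is due to [15, 4]. Selling a very valuable item separately, in the quantity left by the cheap options, and grouping similar items appear in [3, 14]. Reductions from many bidders to one appear in [2]. The main new step is the averaging argument of Lemma 3.5.

Section 2 fixes notation and recalls some tools. Section 3 treats one buyer. Section 4 proves the convergence of the moment relaxation, and Section 5 gives the algorithm. An implementation lemma is proved in the appendix.

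## 2 Preliminaries

### 2.1 Setting and notation

The values $v_{ij}\ge0$ of bidder $i$ for item $j$ are mutually independent. Unless stated otherwise, their laws have finite support and are listed with rational data. We write $N$ for the input length.

Throughout, $1/\varepsilon$ is a sufficiently large integer, $O(\cdot)$ hides universal constants, and $C(\varepsilon)$ denotes a computable function. *Efficient* means in time $C(\varepsilon)N^{O(1)}$. Failure probabilities of sampling estimates can be made exponentially small by repetition, and we do not track them.

A *mechanism* is a pair $(x,p)$ satisfying (1.1). Convex combinations of mechanisms are mechanisms. Condition (1.1) gives

$$u(v)\ge u(v')+(v-v')\cdot x(v'),\tag{2.1}$$

so $x_j$ is nondecreasing in $v_j$.

An auction is Bayesian incentive compatible (BIC) and interim individually rational if each bidder's allocation and payment, averaged over the other bidders, form a mechanism. We denote by $\mathrm{OPT}$ the largest expected revenue of such an auction.

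### 2.2 Border's theorem

Let $X_i\in[0,1]$ be a function of the values of bidder $i$. Call $(X_i)_{i\le m}$ *feasible* if some rule for assigning one item gives it to each bidder $i$ with conditional probability $X_i$, given that bidder's values.

**Proposition 2.1** ([5], and [2, 6] for the algorithm). *The family $(X_i)$ is feasible if and only if*

$$\sum_i\mathbb E[X_i\mathbf 1_{A_i}]\le1-\prod_i(1-\mathbb P(A_i))\tag{2.2}$$

*for all events $A_i$ depending on bidder $i$ only. When the type spaces are listed explicitly, an implementing rule can be computed in polynomial time.*

The necessity of (2.2) also holds when the $A_i$ use independent auxiliary randomness. Since bidders are additive, $\mathrm{OPT}$ is the maximum of $\sum_i\mathbb E\,p_i$ over mechanisms $(x_i,p_i)$ such that $(x_{ij})_i$ is feasible for every $j$.

### 2.3 Two elementary properties

A *menu* is a set of options, including a null option. An option $o$ has a benefit $b(v,o)$ and a fee $f(o)\ge0$, and the buyer maximizes $b-f$. The *regret* of $o$ at $v$ is the amount by which it falls short of this maximum. The following discounting argument is usually attributed to Nisan; see [17].

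**Lemma 2.2.** *Suppose that $o$ has regret $e$ at $v$. After all fees are multiplied by $1-\varepsilon$, the buyer pays a fee of at least $(1-\varepsilon)(f(o)-e/\varepsilon)$.*

*Proof.* Let $o'$ be the new choice. Add the inequalities $b(v,o')-(1-\varepsilon)f(o')\ge b(v,o)-(1-\varepsilon)f(o)$ and $b(v,o)-f(o)\ge b(v,o')-f(o')-e$. ∎

**Lemma 2.3.** *Let $s_j=s_j(v_j)\ge0$ satisfy $t\,\mathbb P(s_j\ge t)\le B$ for all $j,t$, and let $0\le\psi(v)\le\sum_js_j$. Then $\mathbb E\psi$ can be estimated within $\zeta B$ from $(N/\zeta)^{O(1)}$ evaluations.*

*Proof.* Partition according to the first index $j$ maximizing $s_j$ and the value $v_j$. There are at most $N$ parts. Each has a computable probability and a product conditional law. On each part, its probability times $\psi$ is at most $nB$. Sample each part separately. ∎

## 3 Existence of small near-optimal menus for one buyer

### 3.1 General case

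Let $c_j:[0,1]\to\mathbb R_+$ be convex, nondecreasing and piecewise linear, with $c_j(0)=0$. These costs are part of the input. Write $c(x)=\sum_jc_j(x_j)$. The *profit* of a mechanism is $\pi=p-c(x)$, and $\mathrm{Prof}(c)$ is the largest expected profit. Set

$$w_j(v,x)=vx-c_j(x),\qquad w_j^+(v,y)=\max_{0\le x\le y}w_j(v,x).$$

Errors will be measured using slightly reduced costs:

$$s_j(v)=\max_x\{vx-(1-\varepsilon)c_j(x)\},\qquad S(v)=\sum_js_j(v_j),$$

$$r_j=\int_0^1\max_t\big(t-(1-\varepsilon)c_j'(y)\big)_+\mathbb P(v_j\ge t)\,dy.$$

If all $r_j$ vanish, the null mechanism is optimal. Otherwise let $B$ be the unique positive solution of

$$B=\sum_j\big(r_j+\mathbb E\min(s_j,B)\big).$$

**Theorem 3.1.** *One can efficiently compute a list of at most $C(\varepsilon)$ efficiently evaluable mechanisms, all satisfying $p\ge c(x)$, one of which has expected profit at least $\mathrm{Prof}(c)-O(\varepsilon)(\mathrm{Prof}(c)+B)$.*

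**Corollary 3.2.** *An efficient randomized algorithm finds a mechanism with $p\ge c(x)$ such that, for every mechanism $(x',p')$,*

$$\mathbb E[p-c(x)]\ge\mathbb E[(1-\varepsilon)p'-c(x')].$$

The proofs require three lemmas.

**Lemma 3.3.** *We have $t\,\mathbb P(s_j\ge t)\le r_j$. For the cost $(1-\varepsilon)c$, an explicit mechanism has nonnegative profit and expected profit at least $B/100$.*

*Proof.* For the first claim, use $s_j(v)=\int_0^1(v-(1-\varepsilon)c_j'(y))_+dy$ at the smallest support point with $s_j(v)\ge t$.

In the integrand defining $r_j$, take the least optimal price among the support points and $+\infty$. It is nondecreasing in $y$. Using it as the marginal price of item $j$ earns $r_j$. This suffices if $R:=\sum_jr_j\ge B/100$.

Otherwise, $\sum_j\min(s_j,B)$ has mean $B-R$ and variance at most $2RB$. By Chebyshev's inequality, the right to buy everything at cost, offered for a fee $B/2$, is accepted with probability at least $1/2$. ∎

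Normalize $B=1$ and put $\omega_j=r_j+\mathbb E\min(s_j,1)$. For $t>0$ and $h\ge1$,

$$\sum_j\omega_j=1,\qquad \mathbb P(s_j\ge t)\le\frac{\omega_j}t,\qquad \mathbb E\min(s_j,h)\le\omega_j(1+\log h).\tag{3.1}$$

### 3.2 Very large values

Let $h$ be one of the first $1/\varepsilon$ terms of the sequence $h_0=\varepsilon^{-2}$, $h_{k+1}=h_k^4$. Put $M=h^2$, $H=h^4$ and $\tilde v_j=v_j\mathbf 1_{s_j\le h}$. By (3.1),

$$\mathbb E\,S(\tilde v)^2\le(1+\log h)^2+2h\le4h.\tag{3.2}$$

Change the unit of item $j$ so that the largest quantity costing at most $M$ becomes $1$. Allocations now range over an interval $[0,\ell_j]$ with $\ell_j\ge1$, while $s_j$ and $r_j$ are unchanged. We have $c_j(1)\le M$, and therefore $\tilde v_j\le h+M\le2M$.

For $\beta\ge0$, let $\theta_j(\beta)$ be the maximum of $(t-\beta)\mathbb P(v_j\ge t)$ over support points with $s_j(t)>H$. We also allow $t=+\infty$, with value zero. Define

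$$T_j(X)=\int_X^{\ell_j}\theta_j(c_j'(y))\,dy\le r_j,\qquad \rho_j=\theta_j(0).$$

Since $\rho_j-\beta\omega_j/H\le\theta_j(\beta)\le\rho_j$, the function $T_j$ is almost affine on $[0,1]$:

$$0\le T_j(X)-T_j(0)+\rho_jX\le M\omega_j/H.\tag{3.3}$$

Taking $X=1$ gives $\rho_j\le2\omega_j$.

**Lemma 3.4.** *For one of the values of $h$, there is a mechanism on $\mathbb R_+^n$ with $c(x)\le p\le M$ such that, with $X_j=\max_vx_j(v)\le1$,*

$$(1-\varepsilon)\mathrm{Prof}(c)\le\mathbb E\,\pi(\tilde v)+\sum_jT_j(X_j)+O(\varepsilon).$$

*Proof.* Start with an optimal mechanism. After deleting options of negative profit, we have $v\cdot x\ge p\ge c(x)$. Every mechanism with this property satisfies

$$0\le\pi\le S,\qquad 0\le u\le S,\qquad \varepsilon\,v\cdot x\le S.\tag{3.4}$$

Choose $h$ so that the event $h<\max_js_j\le H$ carries at most a fraction $\varepsilon$ of the profit.

The new mechanism offers only the options of price at most $M$, and preserves the original choice whenever it remains available. If $p>M$, then $S>\varepsilon M$. By (3.2), the profit lost on $\{\max_js_j\le h\}$ is at most $4h/(\varepsilon M)\le4\varepsilon$.

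It remains to bound the original profit on $\{\max_js_j>H\}$. As in [7], single out the first index $j$ maximizing $s_j$. Then

$$\pi\le(v_jx_j-u)-c_j(x_j)+\sum_{k\ne j}s_k.$$

Given $s_k$, some other coordinate reaches $\max(H,s_k)$ with probability at most $1/\max(H,s_k)$. The last sum thus contributes at most $(1+\log H)/H$ in total.

Fix $j$ and $v_{-j}$. The relevant values of $v_j$ form an upper set. Let $t(y)$ be the least of them receiving at least $y$, or $+\infty$ if there is none. We claim that

$$v_jx_j-u-c_j(x_j)\le M+\int_{X_j}^{\ell_j}\big(t(y)-c_j'(y)\big)\mathbf 1_{v_j\ge t(y)}\,dy.$$

Indeed, $u\ge v_jX_j-M$. This proves the claim when $x_j\le X_j$, and for the first value with $x_j>X_j$. Between consecutive values, (2.1) bounds the increase of $v_jx_j-u$ by the larger value times the increase of $x_j$. The claim follows by induction.

Integration over the upper set gives at most $M\omega_j/H+T_j(X_j)$. Summing over $j$ completes the proof. ∎

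### 3.3 Items with close moments

When $\omega_j>0$, write $\tilde v_j=q_j(z_j)$, where the $z_j$ are independent and uniform on $(0,1/\omega_j]$. The function $q_j$ is nonincreasing, and we extend it by zero. In this subsection $s_j$ is evaluated at $\tilde v_j$. By (3.1),

$$s_j(q_j(z))\le1/z.\tag{3.5}$$

Given an integer $K\ge2$, let $\eta=\varepsilon^2/(MK)$. For $0<\omega_j\le1/(2K)$, set

$$\alpha_j=\frac{\omega_j}{1-K\omega_j}\le2\omega_j,\qquad G_j(y)=\mathbb E[w_j^+(\tilde v_j,y)\mid z_j>K].$$

The function $G_j$ is concave and nondecreasing, with values in $[0,\alpha_j]$.

We record the following data for item $j$:

- the averages of $q_j$ over consecutive intervals of length $\eta/(8M)$ covering $(0,K]$;
- the numbers $q_j(K)$ and $\rho_j/\alpha_j$;
- the numbers $c_j(y)$ and $G_j(y)/\alpha_j$, for $y\in\eta\mathbb Z\cap[0,1]$.

Round these data down to multiples of $\eta/(2K)$. This defines at most $L=L(M,K,\eta)$ classes. Within a class, the data differ by at most $\eta$, and monotonicity gives $\int_0^K|q_j-q_{j'}|\le\eta$. Put

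$$\gamma=\eta^2/L,\qquad K'=\gamma^{-4}.$$

Each item with $\omega_j>1/K'$ forms a *heavy group* by itself. Divide the remaining items of each class into *light groups* of total $\omega$-weight between $\gamma$ and $2\gamma$. Discard the leftovers and the items of weight zero. There are at most $K'$ heavy groups and $1/\gamma$ light groups, and the discarded weight is at most $\eta^2$.

For any group let $\bar c_g=\max_{j\in g}c_j$. For a light group let $\bar q_g=\max_{j\in g}q_j(K)$, and let $\alpha_g,G_g,\rho_g$ be the sums over its items.

A *standard option* specifies a fee in $\eta\mathbb Z\cap[0,4M/\gamma]$. For each group it also specifies a quantity $y_g\in(\eta/K')\mathbb Z\cap[0,1]$ and one of two modes:

- **One:** the buyer takes $y_g$ units of one item of their choice in $g$, and pays $\bar c_g(y_g)$.
- **All:** the buyer may take up to $y_g$ units of every item in $g$, at production cost.

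The benefit of the option is the value received minus these payments. The seller's profit is at least the fee. The number of standard options does not depend on $n$.

Finally, $K$ will be one of the first $h^2$ terms of $K_0=2$, $K_{k+1}=2K_k'$.

**Lemma 3.5.** *Consider the mechanism of Lemma 3.4. For one of the values of $K$, there are a menu of standard options, an event $\mathcal E'$, and a random option $o$ of the menu such that*

$$\mathbb E[f(o);\mathcal E']\ge\mathbb E\,\pi(\tilde v)-O(\varepsilon),\qquad \mathbb E[\text{regret of }o\text{ at }\tilde v;\mathcal E']=O(\varepsilon^2).$$

*The largest quantities $X_j'$ offered in this menu satisfy $\sum_jT_j(X_j')\ge\sum_jT_j(X_j)-O(\varepsilon)$.*

*Proof.* **Step 1: choice of $K$.** Define

$$W=\sum_js_j\mathbf 1_{K/2<z_j\le K'},\qquad D=\sum_j\mathbf 1_{z_j\le K}\big(q_j(K)-q_j(K')\big)x_j(\tilde v).$$

Summed over the candidates for $K$, these are at most $S$ and $\tilde v\cdot x\le S/\varepsilon$, respectively. By (3.2), some candidate satisfies

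$$\mathbb EW+\mathbb ED\le4\varepsilon^2.\tag{3.6}$$

From now on restrict both sums to items in light groups. Call such an item *high* if $z_j\le K$, *intermediate* if $K<z_j\le K'$, and *low* otherwise.

**Step 2: planting an intermediate item.** Let $\mathcal E$ be the event that no light group contains two high items. Its complement has probability at most $2\gamma K^2$.

On $\mathcal E$, the *profile* $a$ records the values of the heavy items. For each light group it records whether there is a high item and, if so, its coordinate $z_j$, but not its identity. Let $A=A(a)$ consist of the heavy groups and the groups with a high item. Write $|a|$ for the number of high items, so that $\mathbb E[|a|;\mathcal E]\le K$.

Define a law $\mathbb P^a$ as follows. In each light group, draw all coordinates conditionally on exceeding $K$. Independently choose $J_g=j$ with probability $\alpha_j/\alpha_g$. Overwrite $z_{J_g}$ by the recorded coordinate if $g\in A$, and by a uniform point of $(K,K']$ otherwise. In a heavy group, $J_g$ is its only item and has the recorded value. Discarded items keep their original laws.

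For $g\in A$, this is the true conditional law given $a$. For $g\notin A$, its density with respect to that law is

$$\frac{\#\{\text{intermediate items of }g\}}{(K'-K)\alpha_g}.$$

This density has mean $1$ and variance at most $2\gamma^3$. The product of the densities therefore has variance at most $4\gamma^2$. For every square-integrable $\Psi$,

$$\big|\mathbb E^a\Psi-\mathbb E[\Psi\mid a]\big|\le2\gamma\,\mathbb E[\Psi^2\mid a]^{1/2}.\tag{3.7}$$

**Step 3: the options.** Put

$$\xi_g=\mathbb E^ax_{J_g},\qquad U(a)=\mathbb E^au,\qquad P(a)=\mathbb E^a\Big[\sum_{g\in A}\tilde v_{J_g}x_{J_g}-u\Big]\le M.$$

Let $\lfloor\cdot\rfloor$ and $\lceil\cdot\rceil$ denote rounding to $\eta\mathbb Z$. Define $o(a)$ as follows.

- For a heavy group, use mode One, with $\xi_g$ rounded down to $(\eta/K')\mathbb Z$.
- For a light group in $A$, use mode One, with $y_g=\lfloor\mathbb E^a\lfloor x_{J_g}\rfloor\rfloor\in[\xi_g-2\eta,\xi_g]$.
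- For a group outside $A$, use mode All, with $y_g=\lceil\mathbb E^a\lceil x_{J_g}\rceil\rceil\in[\xi_g,\xi_g+2\eta]$.

Its fee is

$$f(a)=\Big\lceil P(a)-\sum_{g\in A}\bar c_g(y_g)+\sum_{g\notin A}G_g(y_g)+\mathbb E^aD+\eta|a|\Big\rceil\le4M/\gamma.$$

The menu consists of the null option and all $o(a)$ with $f(a)\ge0$. Take $o=o(a)$ and $\mathcal E'=\mathcal E\cap\{f(a)\ge0\}$.

**Step 4: the regret.** Fix a realization in $\mathcal E$ with profile $a$. For $g\in A$, let $t_g$ be the realized value of its heavy or high item. Define

$$e=\sum_{g\in A}\mathbb E^a|\tilde v_{J_g}-t_g|,\qquad F=\sum_{g\text{ light}}\max_{y\in\eta\mathbb Z\cap[0,1]}\Big|\sum_{j\in g}w_j^+(\tilde v_j,y)\mathbf 1_{z_j>K}-G_g(y)\Big|.$$

The closeness of the $q_j$ within a class gives $\mathbb E[e;\mathcal E]\le\eta$.

For fixed $g$ and $y$, the sum over low items has variance at most $2\gamma/K'$, by (3.5). Intermediate items contribute at most $2\mathbb EW$ to $\mathbb EF$. Removing the conditioning in the $G_j$ costs at most $\sum_jK\omega_j\alpha_j\le2K/K'$. Hence

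$$\mathbb EF\le\frac{2}{\gamma\eta}\sqrt{\frac{2\gamma}{K'}}+2\mathbb EW+\frac{2K}{K'}=O(\varepsilon^2).$$

Let $a'$ be any profile, and mark its associated quantities with primes. Using the same random draws, construct value vectors $V\sim\mathbb P^a$ and $V'\sim\mathbb P^{a'}$. They differ only at the $J_g$ with $g\in A\cup A'$. For $g\in A\setminus A'$ we have $V'_{J_g}\le\bar q_g$. For $g\in A'\setminus A$ we have

$$V_{J_g}\ge\bar q_g-\eta-\big(q_{J_g}(K)-q_{J_g}(K')\big).$$

Apply (2.1) to $V,V'$ and take expectations. This yields

$$\sum_{A\cap A'}t_g\xi_g'+\sum_{A'\setminus A}\bar q_g\xi_g'+\sum_{A\setminus A'}(t_g-\bar q_g)\xi_g'\le U(a)+e+P(a')+\mathbb E^{a'}D+\eta|a'|.\tag{3.8}$$

We compare the left side with the realized benefit of $o(a')$. In a light group of $A\cap A'$, every value is at most $t_g+\eta$. In a group of $A'\setminus A$, every value is at most $\bar q_g$. In a group of $A\setminus A'$, the high item $j$ contributes

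$$w_j^+(t_g,y_g')\le s_j(q_j(K))+(t_g-q_j(K))y_g'\le s_j(q_j(K))+(t_g-\bar q_g)\xi_g'+5M\eta.$$

The other items sold in mode All contribute at most $\sum_{g\notin A'}G_g(y_g')+F$. Thus, simultaneously for all $a'$,

$$b(\tilde v,o(a'))-f(a')\le U(a)+e+F+\sum_{j\text{ high}}s_j(q_j(K))+5M\eta|a|.\tag{3.9}$$

The right side is nonnegative, so it also bounds the utility of the null option. On the other hand, choosing the heavy and high items in $o(a)$ gives

$$b(\tilde v,o(a))-f(a)\ge U(a)-e-F-\mathbb E^aD-5M\eta(|a|+1).\tag{3.10}$$

By monotonicity, the sum over high items in (3.9) has expectation at most $2\mathbb EW$. By (3.2), (3.4), (3.6) and (3.7), the average of $\mathbb E^aD$ is $O(\varepsilon^2)$. Since $M\eta K=\varepsilon^2$, subtracting (3.10) from (3.9) proves the regret bound.

**Step 5: the fees.** Let $Q=\sum_{j\text{ heavy or high}}w_j(\tilde v_j,x_j)-u$, so that $|Q|\le M+S$. For a light group in $A$, closeness of the costs on the grid and Jensen's inequality give

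$$\bar c_g(y_g)\le\mathbb E^ac_{J_g}(x_{J_g})+\eta.$$

For a heavy group this holds without $\eta$. Consequently,

$$f(a)\ge\mathbb E^aQ+\sum_{g\notin A}G_g(y_g).\tag{3.11}$$

Condition on $a$ and fix $j\in g\notin A$. Let $\hat x_j$ be the allocation of $j$ after $z_j$ is replaced by an independent uniform point of $(K,K']$. If $j$ is low, monotonicity gives $x_j\le\hat x_j$. Moreover, $\hat x_j$ is independent of $z_j$. Therefore

$$\mathbb E\Big[\sum_{j\in g\text{ low}}w_j(\tilde v_j,x_j)\,\Big|\,a\Big]\le\sum_{j\in g}\mathbb E[G_j(\hat x_j)\mid a].$$

The right side is $\alpha_g$ times the expectation of $G_{J_g}(x_{J_g})/\alpha_{J_g}\in[0,1]$, when an intermediate item is planted in $g$ only. Planting in the other groups changes this expectation by at most $2\gamma$, by the density bound of Step 2. Closeness within the class and concavity of $G_g$ now give

$$\mathbb E\Big[\sum_{j\in g\text{ low}}w_j(\tilde v_j,x_j)\,\Big|\,a\Big]\le G_g(y_g)+(\eta+2\gamma)\alpha_g.\tag{3.12}$$

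Recall that $\pi=\sum_jw_j-u$. The terms not covered by $Q$ and (3.12) come from intermediate items, discarded items, and low items in groups of $A$. Their expected total is at most

$$\mathbb EW+\eta^2(1+\log h)+2\gamma K=O(\varepsilon).$$

The complement of $\mathcal E$ contributes at most $2M\gamma K^2=O(\varepsilon)$ to $\mathbb E\pi$. Combine (3.11) and (3.12), and apply (3.7) to $Q$. This proves the fee bound on $\mathcal E$. Removing negative fees can only improve it.

**Step 6: the largest quantities.** For heavy and discarded items, $X_j'\le X_j$. In a light group, the common value $X_g'$ is at most $\sum_{j\in g}\alpha_jX_j/\alpha_g+2\eta$. Since $|\rho_g/\alpha_g-\rho_j/\alpha_j|\le\eta$,

$$\rho_gX_g'\le\sum_{j\in g}\rho_jX_j+5\eta\alpha_g.$$

The last assertion follows from (3.3). ∎

### 3.4 Completion of the proofs

*Proof of Theorem 3.1.* Enumerate $h$, $K$ and all menus of standard options. Given such a menu, let $X_j'$ be its largest quantities.

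Let $t_j(y)$ be the least price attaining $\theta_j(c_j'(y))$. It is nondecreasing in $y$ and at least $c_j'(y)$. For each support point $v_j$, let $x$ be the right endpoint of $\{y>X_j':t_j(y)\le v_j\}$, if this interval is nonempty. Add the option selling $x$ units of item $j$ alone for

$$2M+\int_{X_j'}^xt_j(y)\,dy.$$

Its fee is this price minus $c_j(x)$, which is nonnegative. Finally multiply all fees by $1-\varepsilon$. This produces the list, and best responses in each menu can be computed efficiently.

Consider the menu supplied by Lemma 3.5. Before discounting, the added options give $\tilde v$ nonpositive utility, because $\tilde v_j\le2M$ and $\tilde v_j<t_j(y)$. By Lemma 2.2, the expected profit at $\tilde v$ is at least $(1-\varepsilon)\mathbb E\pi(\tilde v)-O(\varepsilon)$. Restrict to $\{\max_js_j(v_j)\le h\}$, where $v=\tilde v$. By (3.1), (3.4) and independence, this loses at most $(1+\log h)/h=O(\varepsilon)$.

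Next suppose that $j$ is the only item with $s_j(v_j)>H$. Standard options, and added options for other items, give utility at most $v_jX_j'+\sum_{k\ne j}s_k$. The option associated with $v_j$, when it exists, is the best added option for $j$ and gives utility at least $v_jX_j'-2M$. The total expected regret on these events is therefore at most $(2M+1+\log H)/H=O(\varepsilon^2)$. The corresponding expected fees total at least $(1-1/H)\sum_jT_j(X_j')$.

Apply Lemma 2.2 again and add the contributions of these disjoint events. Lemmas 3.4 and 3.5 give the result. ∎

*Proof of Corollary 3.2.* Apply Theorem 3.1 to $c/(1-\varepsilon)$ and append the mechanism of Lemma 3.3 to the list. By Lemma 2.3, all expected profits for the cost $c$ can be estimated within $\varepsilon B$. The largest is at least $B/100$. The mechanism with the best estimate therefore earns at least $(1-O(\varepsilon))\mathrm{Prof}(c/(1-\varepsilon))$. Rescaling $\varepsilon$ proves the claim. ∎

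### 3.5 The case without costs

**Theorem 3.6.** *Let one additive buyer have $n$ independent values, with arbitrary laws and finite optimal revenue. Some menu of at most $n+C(\varepsilon)$ priced lotteries earns a fraction $1-\varepsilon$ of this revenue.*

*Proof.* First assume finite supports and take $c=0$. Then $B\le100\,\mathrm{Prof}(0)$.

In Step 3, use mode All for every group, and add $\sum_{g\in A\text{ light}}G_g(y_g)$ to the fee before rounding. The definition of $F$ shows that (3.9) still holds. In (3.10) we lose at most a further $4\gamma|a|$. The rest of the proof is unchanged. Each standard option is now a single lottery. Since $t_j(y)$ is constant, at most one option is added for each item.

For general laws, put $v_j'=\zeta\lfloor v_j/\zeta\rfloor\mathbf 1_{v_j\le T}$, with ordinary integer rounding. On $\{\max_jv_j\le T\}$, an option optimal for one of $v,v'$ has regret at most $n\zeta$ for the other. Lemma 2.2, applied to closed menus, transfers mechanisms in both directions.

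For a fixed near-optimal mechanism at $v$, the complementary event carries $o(1)$ revenue as $T\to\infty$. For any mechanism at $v'$, it carries at most $\sum_j\mathbb P(v_j>T)\sum_k\mathbb Ev_k'$. This also tends to zero, because $t\,\mathbb P(v_j\ge t)$ is bounded by the optimal revenue. Take $T$ large and $\zeta$ small, and rescale $\varepsilon$. ∎

**Example 3.1.** The order $n$ is necessary, as an elementary example shows (compare [3]). Let $v_j=2^j$ with probability $2^{-j}$, and zero otherwise. Separate sales earn $n$. Since $\mathbb P(\sum_jv_j\ge t)\le4/t$, each lottery earns at most $4$.

## 4 Convergence of the moment constraints towards the supply constraint

Let $\delta=\varepsilon^2$ and $\Sigma=\{\delta,2\delta,\dots,1\}$. Let $\chi(y)$ equal $0$ for $y\le0$, $y^2/(2\delta^2)$ on $[0,\delta^2]$, and $y-\delta^2/2$ beyond. Our test functions are

$$\varphi_\tau(y)=\chi(y-\tau)+\delta y.$$

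For $\tau\ge\delta$ and $y\in[0,1]$, they satisfy

$$(y-\tau)_+\le\varphi_\tau(y)\le(y-\tau)_++\delta y.\tag{4.1}$$

For $\sigma\in\Sigma$ and $\tau\in[\sigma,1]$, put

$$k_\sigma(\tau)=\tau-\sigma-\sigma\log\frac\tau\sigma=\max_{0\le q<1}\{\tau q+\sigma\log(1-q)\}.$$

Given thresholds $\tau_{i\sigma}\in[\sigma,1]$, define

$$\Gamma_0=\sum_i\mathbb EX_i-1,\qquad \Gamma_\sigma=\sum_i\big(\mathbb E\varphi_{\tau_{i\sigma}}(X_i)+k_\sigma(\tau_{i\sigma})\big)-(1-\sigma+\sigma\log\sigma)-\delta.$$

These functions are jointly convex in $(X,\tau)$ and separate across bidders. One-parameter forms of Border's condition are not new: see [12] for symmetric bidders, and we recall a related asymmetric reduction by Andreyanov, Krasikov and Suzdaltsev. We need the following quantitative version.

**Theorem 4.1.** *If $X$ is feasible, some choice of thresholds makes $\Gamma_\sigma\le0$ for every $\sigma\in\Sigma\cup\{0\}$. Conversely, if all these quantities are at most $\nu\ge0$, then $X/(1+2\varepsilon+\nu/\varepsilon)$ is feasible.*

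*Proof.* Fix $\sigma\in\Sigma$. Let $\tau_i$ be the least $\tau\in[\sigma,1]$ with $\mathbb P(X_i>\tau)\le1-\sigma/\tau$. With auxiliary randomness, choose an event $A_i$ between $\{X_i>\tau_i\}$ and $\{X_i\ge\tau_i\}$ of probability $1-\sigma/\tau_i$. Write $Y=\prod_i(1-\mathbb P(A_i))$. By (2.2),

$$\sum_i\big(\mathbb E(X_i-\tau_i)_++k_\sigma(\tau_i)\big)=\sum_i\mathbb E[X_i\mathbf 1_{A_i}]+\sigma\log Y\le1-Y+\sigma\log Y.$$

The right side is maximal at $Y=\sigma$. The first assertion follows from (4.1) and $\sum_i\mathbb EX_i\le1$.

Conversely, take arbitrary events $A_i$, define $Y$ as above, and let $I=\sum_i\mathbb E[X_i\mathbf 1_{A_i}]$. If $Y>1-\varepsilon$, then

$$I\le\sum_i\mathbb P(A_i)\le-\log Y\le(1+2\varepsilon)(1-Y).\tag{4.2}$$

If $\delta\le Y\le1-\varepsilon$, choose $\sigma\in\Sigma$ with $Y-\delta<\sigma\le Y$. The variational formula for $k_\sigma$ and (4.1) give

$$I\le1-\sigma+\sigma\log(\sigma/Y)+\delta+\nu\le1-Y+2\delta+\nu.$$

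If $Y<\delta$, the same final bound follows from $\Gamma_0\le\nu$. In both cases $1-Y\ge\varepsilon$, so $I\le(1+2\varepsilon+\nu/\varepsilon)(1-Y)$. Apply Proposition 2.1. ∎

## 5 An algorithm to approximate optimal auctions

**Theorem 5.1.** *For any numbers of additive bidders and items with independent values, a randomized algorithm running in time $C(\varepsilon)N^{O(1)}$ produces, with probability at least $1-2^{-N}$, an auction with the following properties. It is exactly BIC and ex post individually rational, and its expected revenue is at least $(1-\varepsilon)\mathrm{OPT}$. On every bid profile it runs in expected time $C(\varepsilon)N^{O(1)}$.*

We use the following lemma, proved in the appendix.

**Lemma 5.2.** *Let $(x_i,p_i)$ be efficiently evaluable mechanisms with $p_i\ge0$, such that $(x_{ij})_i$ is feasible for each $j$. An efficient randomized algorithm constructs an ex post individually rational auction whose interim mechanisms are exactly $(1-3\varepsilon)(x_i,p_i)$. Its expected running time is $C(\varepsilon)N^{O(1)}$.*

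### 5.1 The iteration

Write $\Gamma=(\Gamma_{j\sigma})$ for the constraints of Section 4 over all items. Fix $\Lambda>0$. We maintain thresholds $\tau$ and multipliers $\mu_{j\sigma}\ge0$ with total at most $\Lambda$. Put $\vartheta=\varepsilon\delta^3$. Round $t$ consists of two operations.

1. For every bidder, apply Corollary 3.2 with accuracy $\varepsilon\vartheta$ to the costs
$$c_{ij}(y)=\mu_{j0}^t\,y+\sum_{\sigma\in\Sigma}\mu_{j\sigma}^t\varphi_{\tau_{ij\sigma}^t}(y).$$
Denote the resulting mechanisms by $(x^t,p^t)$ and their total revenue by $R^t$.
2. Take a projected gradient step for $\mu$ along $\Gamma^t=\Gamma(x^t,\tau^t)$. Take one for $\tau$ along $-d^t$, where $d^t=\nabla_\tau(\mu^t\cdot\Gamma)(x^t,\tau^t)$.

After $(mn/\varepsilon)^{O(1)}$ rounds, form the averages $(\bar x,\bar p,\bar\tau)$.

With $\mu_j=\mu^t_{j0}+\sum_{\sigma\in\Sigma}\mu_{j\sigma}^t$, the costs satisfy

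$$c_{ij}(y)\ge\delta\mu_jy,\qquad c_{ij}''\le\mu_j/\delta^2.\tag{5.1}$$

Their piecewise linear interpolants on a mesh of size $\varepsilon\vartheta\delta^3$ thus lie between $c_{ij}$ and $(1+\varepsilon\vartheta)c_{ij}$. We give these interpolants to Corollary 3.2, which at most doubles its error. Gradients are estimated by sampling, and iterates are rounded, with inverse polynomial precision.

### 5.2 Proof of Theorem 5.1

We may assume $\mathrm{OPT}>0$. Suppose first that $4\,\mathrm{OPT}/\varepsilon\le\Lambda\le8\,\mathrm{OPT}/\varepsilon$. Let $(x^*,p^*)$ be optimal, with thresholds $\tau^*$ given by Theorem 4.1.

Compare the mechanisms of round $t$ with $(1-\vartheta)(x^t,p^t)+\vartheta(x^*,p^*)$. By (5.1), the Taylor remainder of the total expected cost is at most

$$\frac{\vartheta^2}{\delta^2}\sum_{i,j}\mu_j\mathbb E(x_{ij}^*+x_{ij}^t)\le\frac{\vartheta^2}{\delta^2}\Big(\Lambda+\frac{R^t}\delta\Big).$$

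Here we used the feasibility of $x^*$ and the fact that $p^t$ covers the cost. Dividing the inequality of Corollary 3.2 by $\vartheta$ gives

$$\mathrm{OPT}-R^t\le\sum_{i,j}\mathbb E\big[c_{ij}'(x_{ij}^t)(x_{ij}^*-x_{ij}^t)\big]+O(\varepsilon)(\mathrm{OPT}+R^t).$$

By joint convexity and $\Gamma(x^*,\tau^*)\le0$, the sum on the right is at most

$$-\mu^t\cdot\Gamma^t+d^t\cdot(\tau^t-\tau^*).$$

We now use the regret bound of [19]. On a convex set of diameter $D$, with gradients of norm at most $G$, projected gradient steps of size $D/(G\sqrt T)$ have average linear regret $O(DG/\sqrt T)$ against every fixed point. After dividing $\mu$ by $\Lambda$, our diameters and gradients are polynomial in $mn/\varepsilon$. Inverse polynomial numerical errors are therefore harmless.

Let $\nu=\max_{j,\sigma}\Gamma_{j\sigma}(\bar x,\bar\tau)_+$. The regret bound and convexity give

$$\operatorname{avg}_t\,d^t\cdot(\tau^t-\tau^*)\le\varepsilon\,\mathrm{OPT},\qquad \operatorname{avg}_t\,\mu^t\cdot\Gamma^t\ge\Lambda\nu-\varepsilon\,\mathrm{OPT}.$$

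Thus the average revenue $\bar R$ satisfies

$$(1-O(\varepsilon))\mathrm{OPT}+\Lambda\nu\le(1+O(\varepsilon))\bar R.$$

Theorem 4.1 also gives $\bar R\le(1+2\varepsilon+\nu/\varepsilon)\mathrm{OPT}$. Since $\Lambda\ge4\,\mathrm{OPT}/\varepsilon$, we conclude that

$$\nu=O(\varepsilon^2),\qquad \bar R\ge(1-O(\varepsilon))\mathrm{OPT}.$$

It remains to choose $\Lambda$. The number $r=\max_{i,j,t}t\,\mathbb P(v_{ij}\ge t)$ satisfies $r\le\mathrm{OPT}\le\sum_{i,j}\mathbb Ev_{ij}\le Nr$. It therefore suffices to try $O(\log N)$ values $\Lambda=2^kr/\varepsilon$.

For each of them, compute by sampling a number $\hat\nu\in[\nu,\nu+\varepsilon^2]$, and divide the averaged mechanisms by $1+2\varepsilon+\hat\nu/\varepsilon$. Every resulting candidate is feasible by Theorem 4.1. Estimate the revenues within $\varepsilon r$ by Lemma 2.3, select the best candidate, and apply Lemma 5.2. Rescaling $\varepsilon$ completes the proof. ∎

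## Appendix A. Proof of Lemma 5.2

Treat each item separately, and write $X_i=x_{ij}$. Give bidder $i$ a label by rounding $X_i$ down to a multiple of $\varepsilon/(4m)$. The labels, viewed as allocation probabilities, satisfy (2.2).

Estimate each label law by a law of full support, within total variation distance $\zeta=\varepsilon^2/(4m^2)$. Each side of (2.2) changes by at most $m\zeta$. Using (4.2) when $1-Y<\varepsilon$, we see that the labels divided by $1+2\varepsilon$ are feasible for the estimated laws. Compute an implementing rule by Proposition 2.1.

Select a provisional winner using this rule with probability $1-\varepsilon$, and uniformly otherwise. Under the true laws, bidder $i$ is selected with conditional probability

$$z\ge a+\frac{\varepsilon}{2m},\qquad a:=(1-3\varepsilon)X_i.$$

We let the provisional winner keep the item with probability exactly $a/z$. This uses a Bernoulli factory, a tool brought to mechanism design in [11].

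A coin of bias $z$ is obtained by simulating the other bidders afresh. Huber [13] produces a coin of bias $2b$ from an expected $O(1/\kappa)$ tosses of a coin of bias $b$, whenever $2b\le1-\kappa$. Apply this with $b=(1-z+a)/2$ and $\kappa=\varepsilon/(2m)$. Complementing the output gives a coin of bias $z-a$.

Repeatedly choose uniformly between the coins of biases $a$ and $z-a$, and stop at the first success. The first coin wins with probability $a/z$, after an expected $2/z\le4m/\varepsilon$ rounds. The interim allocation is therefore exactly $(1-3\varepsilon)x_i$.

Finally, charge bidder $i$ the fraction $p_i(v_i)/(v_i\cdot x_i(v_i))\in[0,1]$ of the reported value of the items received, with $0/0=0$. The interim payment is $(1-3\varepsilon)p_i$, and a truthful bidder never pays more than the value received. ∎
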